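\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fU}{\mathfrak U}\newcommand{\fZ}{\mathfrak Z}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\N}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathcal Q}\newcommand{\Z}{\mathcal Z}
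\newcommand{\sD}{\mathscr D}\newcommand{\sU}{\mathscr U}
\newcommand{\C}{\mathbb C}\newcommand{\bv}{\mathbf v}
\newcommand{\ov}{\overline}\newcommand{\wh}{\widehat}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Frac}{Frac}
\newcommand{\pf}{\noindent\textit{\textbf{Proof:}} }
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Birational quantization of invariants\\ and Duflo's problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Résumé :} Soit $G$ un groupe algébrique linéaire connexe opérant sur une variété $X$. Nous montrons que toute fonction rationnelle homogène invariante sur $T^*X$ est le symbole d'un élément invariant du corps des opérateurs différentiels. Le commutant du corps des invariants est une extension finie du corps engendré par l'algèbre de Lie, et son centre est isomorphe au centre de Poisson de $\C(T^*X)^G$.

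\medskip
\noindent\textbf{Abstract:} Let an arbitrary connected linear algebraic group $G$ act on a variety $X$. We prove that quantization commutes with reduction birationally: every homogeneous invariant rational function on $T^*X$ is the symbol of an invariant element of the skew field of differential operators. The commutant of the skew field of invariants is a finite extension of the skew field generated by the Lie algebra. Its centre is isomorphic to the Poisson centre of $\C(T^*X)^G$. The results extend to twisted cotangent bundles. For algebraic homogeneous spaces they settle the birational forms of the symbol problem, of the commutativity problem and of Duflo's conjecture, for the trivial character and for very general multiples of any character.

\section*{Introduction}

Let $G$ be a connected linear algebraic group over $\C$ and $H$ a connected closed subgroup, with Lie algebras $\g$ and $\h$. The invariant differential operators on $G/H$ form the first of the two algebras
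\[\big(U(\g)/U(\g)\cdot\h\big)^\h\qquad\text{and}\qquad\big(S(\g)/S(\g)\cdot\h\big)^\h ,\]
and their symbols lie in the second, which is a Poisson algebra. The orbit method suggests three questions; see \cite{Du3}, the introduction of \cite{CT} and \cite[\S1]{To2}. Is every invariant the symbol of an invariant operator? Is the first algebra commutative exactly when the second is Poisson commutative? Is the centre of the first isomorphic to the Poisson centre of the second? The last question, posed for half-densities twisted by a character of $\h$, is Duflo's conjecture.

Answers are available for particular classes of spaces. The case of a group is Duflo's theorem \cite{Du1}, whose version for enveloping skew fields is due to Rentschler and Vergne \cite{RV}. For reductive $G$ acting on a smooth affine variety, Knop \cite{Kn} determined the centre and the commutant of the algebra of invariant operators. For nilpotent $G$ the commutativity question was solved by Corwin--Greenleaf \cite{CG} and Fujiwara--Lion--Magneron--Mehdi \cite{FLMM}. For symmetric pairs Torossian \cite{To1} defined a Harish-Chandra homomorphism with values in rational functions. Cattaneo and Torossian \cite{CT} studied these questions through the quantization of coisotropic submanifolds \cite{CF}. They point out that the classical limit of their reduction algebra is not known to contain all the invariants.

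For a general pair the polynomial invariants may be too scarce to reflect the geometry. In an example of \cite[\S1.2]{To2} both algebras reduce to the constants, although the rational invariants do not Poisson commute. Rational invariants, on the other hand, always separate generic orbits, by Rosenlicht's theorem \cite{Ro}. We prove the quantum counterpart of that theorem.

Let $G$ act on any irreducible variety $X$. Write $\D_0$ for the $G$-invariants in the skew field of fractions of the differential operators on $X$, and $\K=\C(T^*X)^G$. We show that:
\begin{enumerate}
\item[(A)] \emph{every homogeneous element of $\K$ is the symbol of an element of $\D_0$;}
\item[(B)] \emph{the commutant of $\D_0$ has finite dimension over the skew field generated by $\g$;}
\item[(C)] \emph{the centre of $\D_0$ is isomorphic to the Poisson centre of $\K$.}
\end{enumerate}
There is no hypothesis on the unipotent radical, on the stabilizers or on the multiplicities. For finite groups, the setting of the noncommutative Noether problem \cite{AD}, statement (A) follows by averaging. For a connected group one cannot average, even in the reductive case, because the action on fractions is not locally finite.

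These results are birational. We do not prove the polynomial form of any of the three questions.

\paragraph{Plan of the paper:}
Section~\ref{s1} recalls twisted differential operators. We use a parameter $\hbar$, so that a character of $\h$ survives in the classical limit, as it does in \cite{CF,CT}.

In Section~\ref{s2} we adapt Knop's completely regular operators to arbitrary groups. They quantize all functions which are algebraic over the moment map (Proposition~\ref{pKnop}). It follows that every invariant lifts to an invariant power series in $\hbar$ (Proposition~\ref{pformal}).

The main difficulty is to replace these series by fractions. Section~\ref{s3} does this for a reductive group extended by a Heisenberg group (Proposition~\ref{psymb}). If one invariant failed to lift, certain multiplicities would double under a fixed translation of the highest weight. This is impossible, since they grow polynomially.

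In Section~\ref{s4} we compute the centre for the same groups by means of a Harish-Chandra homomorphism (Proposition~\ref{pcentre}).

Section~\ref{s5} reduces the general case to the previous one by partial Fourier transforms. The induction follows the pattern of Mackey's method as used by Dixmier \cite{Di} and Duflo \cite{Du2}. It yields the main results (Theorems~\ref{t1} and~\ref{t2}).

Finally, in Section~\ref{s6} we remove the parameter. We obtain (A), (B), (C) (Theorem~\ref{t3}) and the statements for homogeneous spaces with a character (Theorem~\ref{t4}).

\section{Reminders on twisted differential operators}\label{s1}

The ground field $k$ is algebraically closed of characteristic $0$. It will change during the induction.

\subsection{Twisted actions}\label{s11}

\begin{defi}
A \emph{twisted action} consists of a connected linear algebraic group $G$, a smooth irreducible $G$-variety $X$, an equivariant principal bundle $\pi:\widetilde X\to X$ whose group $E=E_s\times E_u$ is the product of a torus and a vector group, and two linear forms $\lambda,\tau\in\fe^*$ with $\tau(\fe_u)=0$.
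\end{defi}

Let $t$ be a central variable and put
\[\sD=(\pi_*\sD_{\widetilde X})^E[t]\,\big/\,\big(e-t\lambda(e)-\tau(e),\ e\in\fe\big).\]
Locally this is $\sD_X[t]$. We filter it by order, with $t$ of order $1$. Let $\A$ be the skew field of fractions of its generic stalk. The opposite of the order is a discrete valuation of $\A$, with central uniformizer $\hbar=1/t$. We write $\wh\A$ for the completion.

Let $\sD_\hbar$ be the sheaf of elements of order $\le0$ in $\sD[\hbar]$. It is locally generated by $\cO_X$, $\hbar$ and the $\hbar\partial_i$. Its quotient by $\hbar$ is the sheaf of functions on the twisted cotangent bundle $M=T^*_\lambda X$. Thus the residue field of $\A$ is the Poisson field $K=k(M)$.

For $B\subset\wh\A$ we write $B^\circ$ for the elements of $B$ of valuation $\ge0$, $\ov B$ for the image of $B^\circ$ in $K$, and $\wh B$ for the closure of $B$.

The action of $G$ on $\A$ is algebraic: the translates $ga$ of an element are specializations of one fraction defined over $k(G)$. Its derivative is $\xi\cdot a=\hbar^{-1}[\mu(\xi),a]$, where $\mu(\xi)\in\Gamma(X,\sD_\hbar)$ is $\hbar$ times the vector field of $\xi$ on $\widetilde X$. The reduction $\bar\mu$ is the moment map of $M$. If a section $\sum f_i\xi_i$ of $\cO_X\otimes\g$ induces the zero vector field on $X$, it induces a vertical field $e:X\to\fe$ on $\widetilde X$, and
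\begin{equation}\label{iso}
\sum f_i\,\mu(\xi_i)=\lambda(e)+\hbar\,\tau(e).
\end{equation}
We put
\[\D=\A^G,\qquad \E=\wh\A^{\,G},\qquad \K=K^G .\]
Since $G$ is connected, $\D$ is the commutant of $\mu(\g)$. Let $\Z$ be the centre of $\D$ and $Z$ the Poisson centre of $\K$. These objects do not change when $X$ is replaced by a stable open subset, and we shall do so freely.

By Rosenlicht's theorem the differentials of elements of $\K$ span the conormal space of a generic orbit. Taking symplectic orthogonals gives the following classical fact (compare \cite{GS}):
\begin{equation}\label{dual}
\{\phi,\K\}=0\iff\phi\text{ is algebraic over }k(\bar\mu(\g))\qquad(\phi\in K).
\end{equation}

\subsection{Two lemmas}

\begin{lem}\label{lrigid}
Let $B\subset B'$ be $k[\hbar]$-subalgebras of $\wh\A^\circ$. Suppose that $B'\cap\hbar\wh\A^\circ=\hbar B'$ and that $\ov{B'}$ is algebraic over $\ov B$. If $[B,\Phi]\subset\hbar^j\wh\A^\circ$, then $[B',\Phi]\subset\hbar^j\wh\A^\circ$. In particular $B$ and $B'$ have the same commutant.
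\end{lem}

\pf Suppose that the least valuation $i$ of an element of $[B',\Phi]$ is smaller than $j$. Then $u\mapsto\hbar^{-i}[u,\Phi]$ induces a nonzero derivation $\ov{B'}\to K$ which vanishes on $\ov B$. This is impossible in characteristic $0$.\fin

\begin{lem}\label{ldisj}
The multiplication map $\A\otimes_\D\E\to\wh\A$ is injective.
\end{lem}

\pf Take a shortest relation $\sum a_id_i=0$ with $a_i\in\A$ and with $d_i\in\E$ left independent over $\D$. We may assume $a_1=1$. Applying $g\in G$ and subtracting gives a shorter relation, so all $a_i$ lie in $\D$. This is a contradiction.\fin

\section{Completely regular operators}\label{s2}

\subsection{Construction}\label{s21}

The construction is Knop's \cite{Kn}; its first steps do not require $G$ to be reductive.

Put $\widetilde\g=\g\oplus kt$. It maps to the operators of order $\le1$, an element $\xi\in\g$ going to $t\mu(\xi)$. Let $\fq$ be the kernel of the symbol map $\cO_X\otimes\widetilde\g\to\gr_1\sD$. After shrinking $X$, we can embed it as an open subset in a smooth projective $G$-variety $X^c$ on which $\fq$ extends to a subbundle. To do so, take an equivariant projective completion \cite{Su}, then the closure of the graph of $\fq$ in its product with a Grassmannian, then an equivariant resolution. The $E_s$-bundle $\widetilde X/E_u$ is given by linearized line bundles, which extend to $X^c$.

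Let $\sU\subset\A$ be the sheaf of rings on $X^c$ generated by $\cO_{X^c}$ and $\widetilde\g$, and let $\sU_n$ be the image of $\cO_{X^c}\otimes U_n(\widetilde\g)$. By (\ref{iso}), a local section of $\fq$ maps to a function $\tau(e)$. This function is regular on $X^c$, because $\tau$ only involves the $E_s$-bundle. Hence we have maps
\[S\big((\cO_{X^c}\otimes\widetilde\g)/\fq\big)\twoheadrightarrow\bigoplus\sU_n/\sU_{n-1}\longrightarrow\gr\A .\]
The composite is injective at the generic point and its source is locally free, so it is injective. Thus $(\sU_n)$ is the order filtration, and $\gr\sU$ is the sheaf of functions on the vector bundle
\[\mathbb T=\fq^\perp\subset X^c\times\widetilde\g^* .\]
Since $\mathbb T\to\widetilde\g^*$ is proper, the cohomology of any coherent sheaf on $\mathbb T$ is finitely generated over $S(\widetilde\g)$.

We put $\fU_+=\Gamma(X^c,\sU)$. As $\gr\fU_+\subset k[\mathbb T]$, this is a finite $U(\widetilde\g)$-module. We also put
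\[\fU=\fU_+[\hbar]^\circ\subset\Gamma(X,\sD_\hbar),\qquad\Q=\Frac\fU_+ .\]
The group $G$ acts locally finitely on $\fU$.

\begin{prop}\label{pKnop}
The ring $\ov\fU$ is finite over $k[\bar\mu(\g)]$. If $B$ is a subalgebra of $\ov\fU$ and $r\in K$ is algebraic over $B$, then $br\in\ov\fU$ for some nonzero $b\in B$.
\end{prop}

\pf The ring $\ov\fU$ is obtained from $\gr\fU_+$ by setting $t=1$. This gives the first assertion.

Let $B_+$ be spanned by the homogeneous elements of $\gr\fU_+$ whose value at $t=1$ lies in $B$. After multiplying $r$ by a nonzero element of $B$ and by a power of $t$, we obtain a homogeneous element of $\Frac\gr\sD$ which is integral over $B_+$. We call it $r$ again. The field $\Frac\gr\sD$ is purely transcendental over $k(\mathbb T)$, and $\mathbb T$ is smooth. So $r\in k[\mathbb T]$.

Consider the multiplicative spectral sequence $(\mathsf E_j,d_j)$ of the filtered sheaf of rings $\sU$, with $\mathsf E_1=H^\bullet(\mathbb T,\cO)$. In cohomological degree $0$ the $\mathsf E_j^0$ are decreasing subrings of $k[\mathbb T]$ with intersection $\gr\fU_+$. The boundaries in degree $1$ form an increasing sequence of submodules of the noetherian module $H^1(\mathbb T,\cO)$. Hence $d_j$ vanishes on $\mathsf E^0_j$ for large $j$.

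Suppose $r\in\mathsf E^0_j$, and let $P$ be a nonzero polynomial of least degree over $B_+$ with $P(r)=0$. The map $d_j$ is a derivation vanishing on $B_+$, so $P'(r)\,d_jr=0$. The element $P'(r)$ is nonzero and algebraic over $B_+$, so it divides in $B_+[r]$ some nonzero $b\in B_+$. Then $b\,d_jr=0$, and we may replace $b$ by a homogeneous component. Thus $br\in\mathsf E^0_{j+1}$. Finitely many steps finish the proof.\fin

\subsection{Invariants in the completion}

\begin{prop}\label{pformal}
The residue field of $\E$ is $\K$.
\end{prop}

\pf Let $\Phi\in\A^\circ$ be invariant modulo $\hbar^j$, with $j\ge1$. It suffices to make it invariant modulo $\hbar^{j+1}$ by adding an element of $\hbar^j\A^\circ$.

The classes $c_g\in K$ of $\hbar^{-j}(g\Phi-\Phi)$ form a cocycle which depends rationally on $g$. The formula $gs=s+c_g$ therefore defines a birational action of $G$ on $M\times\mathbb A^1$, where $s$ is the coordinate on $\mathbb A^1$. Its derivative $\xi\cdot s$ is the class of $\hbar^{-j-1}[\mu(\xi),\Phi]$.

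By Lemma~\ref{lrigid} and Proposition~\ref{pKnop}, the map $u\mapsto\hbar^{-j-1}[u,\Phi]$ induces a derivation $\ov\fU\to K$. It extends to $K$. Consequently a relation $\sum f_i\,d\bar\mu(\xi_i)=0$ with $f_i\in K$ implies $\sum f_i\,(\xi_i\cdot s)=0$. Such relations describe the generic isotropy algebra of $M$. So the generic orbits in $M\times\mathbb A^1$ and in $M$ have the same dimension.

By Rosenlicht's theorem, $K(s)$ contains an invariant which is not in $K$. Its monic numerator and denominator are invariant. We thus find an invariant polynomial $s^d+\psi s^{d-1}+\cdots$ with $d\ge1$. This gives $d\,c_g+g\psi=\psi$. Adding to $\Phi$ the product of $\hbar^j/d$ and a lift of $\psi$ solves the problem.\fin

\section{Case of elementary actions}\label{s3}

\begin{defi}
Write $G=L\ltimes N$, with $L$ reductive and $N$ the unipotent radical. A twisted action is \emph{elementary} if $N=1$, or if $\fn=V\oplus k\mathsf z$ is a Heisenberg algebra ($V=0$ is allowed), $\mathsf z$ is central in $\g$ and $\mu(\mathsf z)=1$.
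\end{defi}

In Sections~\ref{s3} and~\ref{s4} the action is elementary. We choose $V$ stable under $L$, and put $V=0$ when $N=1$.

\subsection{Elimination of the Heisenberg group}\label{s31}

The elements $\mu(V)$ generate a Weyl algebra $\mathcal W$ over $k[\hbar]$. For $\xi\in\fl$ let $q(\xi)\in\mathcal W$ be the symmetrized quadratic element attached to the action of $\xi$ on $V$. Then $\mu'=\mu-q$ commutes with $\mathcal W$ and is a moment map for $L$ on $\A^N$. Classically $M=V\times M'$, where $M'=\{\bar\mu(V)=0\}\simeq M/N$ is symplectic with moment map $\bar\mu'$.

Let $\B$ be a right $\mathcal W$-module with a compatible locally finite action of $G$, on which $\mathsf z$ acts trivially. The elements of $V$ act on $\B$ by commuting locally nilpotent operators, and on $\mathcal W$ as partial derivatives. Taylor's formula gives $\B=\B^N\otimes_{k[\hbar]}\mathcal W$, and likewise modulo $\hbar$. Hence
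\begin{equation}\label{surj}
\B^N\longrightarrow(\B/\hbar\B)^N\quad\text{is surjective.}
\end{equation}

Let $U_\hbar(\fl)$ be defined by the relations $xy-yx=\hbar[x,y]$. Its centre is $k[\hbar,c_1,\dots,c_l]$, where the reductions $\bar c_i$ generate $S(\fl)^L$. We call the $\mu'(c_i)\in\fU$ the \emph{Casimir operators}.

The fibres of $(\bar c_1,\dots,\bar c_l)$ on $\fl^*$ are finite unions of orbits \cite{Ko}. So every invariant element of $k(\bar\mu(\g))$ is algebraic over the $\bar\mu'(\bar c_i)$. By (\ref{dual}), $Z$ is the algebraic closure in $K$ of the field generated by these functions.

Put $\fZ=\fU^G$ and $\Z_1=\Frac\fZ$. By Lemma~\ref{lrigid}, $\Z_1$ is central in $\E$. By (\ref{surj}) and the reductivity of $L$, we have $\ov\fZ=\ov\fU^{\,G}$. Proposition~\ref{pKnop}, applied to the algebra generated by the $\bar\mu'(\bar c_i)$, now gives
\begin{equation}\label{Z1}
\Z_1\subset\Z,\qquad\ov{\Z_1}=Z .
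\end{equation}

\subsection{Covariant operators}

Choose an ample linearized line bundle $\cL_0$ on $X$. Let $\mathscr T$ be the Atiyah algebra of the principal bundle $\widetilde X\times_X\cL_0^\times$. Let $\cL$ be a very ample power of $\cL_0$ such that $\cL\otimes\mathscr T$ is generated by its global sections. Put
\[\B_m=\Gamma(X,\cL^m\otimes\sD_\hbar)\ \subset\ \A_m=\cL^m\otimes\A .\]
The $G$-module $\B_m$ is locally finite, and $\A_m$ is a right $\A$-vector space of dimension one.

Sections of $\cL$, and sections of $\cL\otimes\mathscr T$ multiplied by $\hbar$, map $\B_m$ to $\B_{m+1}$. Let $R=\bigoplus R_m\subset\bigoplus\Gamma(M,\cL^m)$ be the algebra generated by their symbols and by $\bar\mu(\g)$. Then $R_m\subset\ov{\B_m}$, and $K$ is the field of fractions of degree $0$ of $R$. Moreover $R=R^N\otimes S(V)$. So the fractions of degree $0$ of $R^N$ form the field $k(M')$. By (\ref{surj}), every element of $R^N_m$ lifts to $\B_m^N$.

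The formula $\xi*a=a\,\mu'(\xi)+\hbar\,\xi\cdot a$ defines a left action of $U_\hbar(\fl)$ on $\wh\A_m^{\,N}$ which commutes with right multiplication by $\wh\A^{\,N}$. Put
\[\delta_i(a)=\hbar^{-1}\big(c_i*a-a\,\mu'(c_i)\big).\]
The operators $\delta_i$ commute with one another, with $L$, and with right multiplication by $\E$. They do not lower the valuation. Their reductions are the derivations
\[\bar\delta_i=\sum_j\bar\mu'\Big(\frac{\partial\bar c_i}{\partial\xi_j}\Big)\,\xi_j\]
of the algebra of rational sections of the $\cL^m$ on $M'$, where $(\xi_j)$ is a basis of $\fl$. These derivations kill $\K$ and $\bar\mu'(\fl)$.

We shall use a standard consequence of \cite{Ko}. In a finitely generated $U_\hbar(\fl)$-module with a compatible locally finite action of $L$, each isotypic component is finitely generated over the centre. The same holds for $S(\fl)$ and $S(\fl)^L$.

\subsection{A lemma on multiplicities}

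Let $V_\varpi$ be the simple $L$-module of highest weight $\varpi$. Fix $\phi\in\K$. For $m\ge0$ and $\beta\in Z^l$, let $P$ be the space of $L$-finite rational sections of $\cL^m$ on $M'$ which are killed by a power of each $\bar\delta_i-\beta_i$. Let $P'$ be the $\K$-span of the $L$-submodule
\[P''=\{y\in P:\ y\in R^N_mZ,\ \phi y\in R^N_mZ\}.\]
Let $p(\varpi)$ and $p'(\varpi)$ be the dimensions over $\K$ of the spaces of highest weight vectors of weight $\varpi$ in $P$ and $P'$.

\begin{lem}\label{lmult}
One has $p(\varpi)\le\dim V_\varpi$. One can choose $m$, $\beta$ and a dominant weight $\kappa$ so that $P\ne0$ and
\[p'(\varpi+\kappa)\ge p(\varpi)\qquad\text{for all }\varpi .\]
\end{lem}

\pf The generic orbit of $L$ in $M'$ is a homogeneous variety over $\K$, and $L$-finite sections are regular on it. Over an algebraic closure of $\K$ it becomes $L/L_x$. Frobenius reciprocity gives the first assertion.

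\smallskip
\emph{Finite generation of $P$.} Let $\Omega$ be the closure of the image of $M'$ in $\fl^*\simeq\fl$, and let $f$ be the image of $x$. It is a generic point of $\Omega$, and $\fl_x=(T_f\Omega)^\perp$. The fibres of $(\bar c_i)$ on $\Omega$ are finite unions of orbits. By generic smoothness, $T_f\Omega\cap\bigcap\ker d\bar c_i=[\fl,f]$, that is,
\begin{equation}\label{span}
\fl_f=\fl_x+\langle d\bar c_1(f),\dots,d\bar c_l(f)\rangle .
\end{equation}
The elements $d\bar c_i(f)$ are fixed by $L_f$. On the fibre $L_f/L_x$ of $L/L_x\to L\cdot f$, the operator $\bar\delta_i$ is the action of $d\bar c_i(f)$.

This action is semisimple on $L_f$-finite sections. Indeed, let $s$ be the semisimple part of $f$. There are finitely many decomposition classes in $\fl$ \cite{BK}, so one of them contains a dense open subset of $\Omega$. Hence $T_f\Omega\subset[\fl,f]+\fz(\fl_s)$. The nilpotent part of $d\bar c_i(f)$ lies in $\fl_f\cap[\fl_s,\fl_s]$, so it is orthogonal to $T_f\Omega$ and belongs to $\fl_x$. Being nilpotent and fixed by $L_f$, it acts trivially on the sections of $\cL^m$ over the fibre.

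Thus $P$ is a joint eigenspace. By (\ref{span}), a joint eigensection on the fibre is determined by its values at one point of each connected component. So $P$ becomes the space of sections of an equivariant vector bundle on $L\cdot f$. Coadjoint orbits have even dimension, so the boundary of $L\cdot f$ has codimension at least $2$ in the closure. By \cite[5.11.4]{Gr}, $P$ is a finitely generated module over $\K[\bar\mu'(\fl)]$.

\smallskip
\emph{Choice of $m$ and $\beta$.} Let $K_\delta\subset k(M')$ be the field killed by all the $\bar\delta_i$. By (\ref{span}) it is finite over $\K(\bar\mu'(\fl))$. Choose a basis $u_1,\dots,u_n$. The elements $a\in R^NZ$ such that all $au_j$ and $a\phi u_j$ lie in $R^NZ$ form a nonzero graded ideal $\mathfrak d$.

The $\bar\delta_i$ preserve $\mathfrak d$, commute, and are locally finite over $Z$. So they have a homogeneous joint eigenvector in $\mathfrak d\otimes_ZZ'$, for some finite Galois extension $Z'$ of $Z$. Since $Z$ is algebraically closed in $K$, the ring $R^NZ\otimes_ZZ'$ is a domain. The product of the conjugates of the eigenvector is therefore a nonzero joint eigenvector $a\in\mathfrak d$. Let $m$ be its degree and $\beta\in Z^l$ its eigenvalue.

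The module $P'$ is stable under $\bar\mu'(\fl)$ and contains the $au_j$, while $P\subset aK_\delta$. Hence $P/P'$ is a finitely generated torsion module over $\K[\bar\mu'(\fl)]$. Its annihilator is a nonzero $L$-stable ideal, so it contains a highest weight vector $h$. Let $\kappa$ be its weight. Multiplication by $h$ gives the inequality.\fin

\subsection{Surjectivity of the symbol}

\begin{prop}\label{psymb}
For an elementary action, $\ov\D=\K$.
\end{prop}

\pf Suppose that $\phi\in\K$ is not in $\ov\D$. Take $m,\beta,\kappa$ as in Lemma~\ref{lmult}. By (\ref{Z1}) we can lift $\beta_i$ to $b_i\in\Z_1^\circ$, which we let act by right multiplication. We shall prove
\begin{equation}\label{double}
2p'(\varpi)\le p(\varpi)\qquad\text{for all }\varpi .
\end{equation}

Identify $\mathrm{Hom}_L(V_\varpi,\wh\A_m^{\,N})$ with a space of highest weight vectors. Let $\Pi$ be the set of those vectors $a$ such that $(\delta_i-b_i)^na\to0$ for every $i$. It is a right vector space over $\E$. The reductions of its elements of valuation $0$ are highest weight vectors of $P$. The skew field $\E$ is complete, with residue field $\K$ by Proposition~\ref{pformal}. So each finite-dimensional subspace of $\Pi$ has a basis whose reductions are independent over $\K$. Therefore
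\[\dim_\E\Pi\le p(\varpi).\]

Let $y\in P\cap R_m^NZ$ be a highest weight vector of weight $\varpi$. We claim that $y$ lifts to an element of $\Pi\cap\A_m\wh\D$. By complete reducibility it has a lift $a=\sum a_jz_j$, where $z_j\in\Z_1^\circ$ and the $a_j\in\B^N_m$ are highest weight vectors of weight $\varpi$. Let $\B$ be the $L$-stable right $U_\hbar(\fl)$-module generated by the $a_j$, and let $\B_\varpi$ be its space of highest weight vectors of weight $\varpi$. Then $\B_\varpi\wh\Z_1^{\,\circ}$ is stable under the $\delta_i$ and finitely generated over the complete discrete valuation ring $\wh\Z_1^{\,\circ}$.

The $\delta_i$ generate a finite commutative algebra of endomorphisms of this module, which is a product of local rings. The joint eigenvector $y$ singles out one factor, whose maximal ideal contains the $\delta_i-b_i$. Applying the idempotent of this factor to $a$ does not change the reduction and gives an element of $\Pi$. This proves the claim.

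Now choose highest weight vectors $y_1,\dots,y_n\in P''$ of weight $\varpi$, independent over $\K$, with $n=p'(\varpi)$. Since $\phi\notin\ov\D$, the $2n$ vectors $y_j$, $\phi y_j$ are independent over $\ov\D$. Their lifts in $\Pi\cap\A_m\wh\D$ are therefore independent over $\wh\D$. Lemma~\ref{ldisj} shows that
\[(\A_m\otimes_\D\wh\D)\otimes_{\wh\D}\E\longrightarrow\wh\A_m\]
is injective. So the lifts are independent over $\E$, which proves (\ref{double}).

Together with Lemma~\ref{lmult} this gives $p(\varpi+\kappa)\ge2p(\varpi)$. Choose $\varpi$ with $p(\varpi)\neq0$. Then $\dim V_{\varpi+n\kappa}\ge2^n$ for all $n$, contrary to Weyl's dimension formula.\fin

It follows that $\ov\Z\subset Z$. With (\ref{Z1}) we get
\begin{equation}\label{dense}
\ov\Z=Z,\qquad\Z_1\subset\Z\subset\wh\Z_1 .
\end{equation}

\section{Harish-Chandra homomorphism}\label{s4}

\subsection{A family of highest weight vectors}

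Choose a Borel subalgebra $\ft\oplus\fn_L$ of $\fl$ and a Lagrangian subspace $\Lambda\subset V$ stable under it. Put $\fu=\fn_L\oplus\Lambda$ and $\fb=\ft\oplus\fu$. Let $W$ be the Weyl group, and let $\gamma$ be the Harish-Chandra isomorphism from the centre of $U_\hbar(\fl)$ to $k[\hbar][\ft^*]^W$.

Every $G$-orbit in $M$ meets $\{\bar\mu(\fu)=0\}$: first move into $M'$ by $N$, then use $L$. Choose an irreducible component $C$ of this set such that $G\cdot C$ is dense. The closure of its projection to $X$ is stable under $\fb$. Let $X^\circ$ be a small affine open set which meets this closure in a nonempty smooth subvariety $S$, contained in the projection of $C$, on which $\fu$ and $\fb$ have constant rank. Over $S$ the equations $\bar\mu(\fu)=0$ define an affine bundle. It is irreducible, so it is the part $C^\circ$ of $C$ above $X^\circ$.

Put $D=\Gamma(X^\circ,\sD_\hbar)$, let $I_S$ be the ideal of $S$, and consider
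\[\N=D/\big(DI_S+D\mu(\fu)\big).\]
Let $\bv$ be the class of $1$. The elements $\mu(\ft)$ act on $\N$ on the right.

\begin{lem}\label{lN}
There are an affine subspace $\Sigma_0\subset\ft^*$ with rational direction and an element $\nu\in\ft^*$ with the following properties, where $\Sigma=\Sigma_0+\hbar\nu$.
\begin{enumerate}
\item[(i)] $\N$ is a free right module over $k[\hbar][\Sigma]$, with a basis containing $\bv$.
\item[(ii)] $\N/\hbar\N=k[C^\circ]$, and $C^\circ\simeq S\times\mathbb A^n\times\Sigma_0$.
\item[(iii)] $\mu'(c_i)\,\bv=\bv\,\gamma(c_i)|_\Sigma$ for all $i$.
\end{enumerate}
\end{lem}

\pf The module $D/DI_S$ is free on the right over its endomorphism ring $D_S$, with basis the monomials in the normal derivatives. The ring $D_S$ is a ring of twisted operators on $S$, the twist $\tau$ being modified by the determinant of the normal bundle. Its moment map for $\fb$ is induced by $\mu$.

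By (\ref{iso}), the isotropy algebra $\fb_x$ of a point $x\in S$ acts through a character $\lambda_x+\hbar\tau_x$. On $\fu_x$ the form $\lambda_x$ vanishes because $C$ has a point above $x$, and $\tau_x$ vanishes by unipotence. So this character is a linear form on the image $\ft_0$ of $\fb_x$ in $\ft$. It can be computed on a maximal torus of the stabilizer, where only line bundles contribute. Algebraic families of subtori of a torus, and of their characters, are constant. Hence $\ft_0$ is rational, and neither $\ft_0$ nor the form $\lambda_0+\hbar\tau_0$ on it depends on $x$.

Let $h_1,\dots,h_r$ be a basis of a complement of $\ft_0$ in $\ft$. Shrinking $X^\circ$, choose a frame of $TS$ made of vector fields from $\fu$, of the $h_i$, and of $n$ further vector fields. Let $p_1,\dots,p_n\in D_S$ correspond to the latter, and put $\theta_i=\mu(h_i)$. By the Poincaré--Birkhoff--Witt theorem, the monomials $p^\alpha\theta^\beta$ form a basis of $D_S/D_S\mu(\fu)$ over $k[S][\hbar]$. This gives (i) and (ii), for the subspace of $\ft^*$ on which the restriction to $\ft_0$ is $\lambda_0+\hbar\tau_0$.

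For $\xi\in\ft\oplus\fn_L$, the element $q(\xi)$ is congruent modulo $\mathcal W\mu(\Lambda)$ to a fixed multiple of $\hbar\,\mathrm{tr}_\Lambda\xi$. So $\bv$ is a highest weight vector for $\mu'$. Translating our subspace by this multiple and by the usual shift $\hbar\rho$, we obtain (iii).\fin

\subsection{Computation of the centre}

By a \emph{norm} on $G$ we mean a positive definite rational quadratic form, invariant under the Weyl group, on the cocharacters of a maximal torus. A norm induces one on each connected subgroup, and on each quotient by a normal unipotent subgroup. We fix a norm.

We call a construction \emph{canonical} if it is preserved by isomorphisms of normed twisted actions. These may be birational on $X$ and may act on the ground field. We also include the rescalings $(\hbar,\lambda)\mapsto(c\hbar,c\lambda)$, $c\in k^\times$.

\begin{prop}\label{pcentre}
For an elementary action there is a canonical subfield $Z_0\subset\Z^\circ$, containing $k$, such that $\Z=Z_0(\hbar)$ and reduction maps $Z_0$ isomorphically onto $Z$.
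\end{prop}

\pf Let $F=k(\hbar)(\Sigma)$, with its $\hbar$-adic valuation. Let $\wh\N$ be the completion of $\N\otimes_{k[\hbar][\Sigma]}F^\circ$.

\smallskip
\emph{Step 1: $\fZ\,\bv\subset\bv\wh F^\circ$.} Since $G\cdot C$ is dense, restriction to $C$ is injective on $\ov\fZ$. Its image is algebraic over the reductions of the Casimir operators. By Lemma~\ref{lN} these lie in $k(\Sigma_0)$, which is algebraically closed in $k(C)$. So $\ov\fZ$ embeds in $k(\Sigma_0)$, and the inclusion holds modulo $\hbar$.

Suppose it holds modulo $\hbar^j$. Then $u\mapsto\hbar^{-j}u\bv$, taken in $\wh\N/\bv\wh F^\circ$ and reduced modulo $\hbar$, is a derivation of $\ov\fZ$ into a $k(\Sigma_0)$-vector space. It vanishes on the Casimir operators, hence everywhere. So the inclusion holds modulo $\hbar^{j+1}$.

We can thus write $u\bv=\bv\,\zeta(u)$. The map $\zeta$ is a ring homomorphism which preserves the valuation. It extends to $\zeta:\wh\Z_1\to\wh F$.

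\smallskip
\emph{Step 2: $\zeta(\Z)\subset F$.} Let $z\in\Z^\circ$. The sections $a$ of $\sD_\hbar$ with $az\in\sD_\hbar$ form a nonzero $G$-stable sheaf of left ideals, saturated with respect to $\hbar$. Its reduction is a nonzero $G$-stable ideal on $M$, so it does not vanish on $C$. Hence there are $a,b\in D$ with $az=b$ and $a\bv\ne0$.

By (\ref{dense}) we can find $u_n,w_n\in\fZ$ with $\bar w_n\ne0$ and $zw_n-u_n\in\hbar^n\A^\circ$. Then $bw_n-au_n\in\hbar^nD$. Applying this to $\bv$ and passing to the limit gives
\[b\bv=a\bv\,\zeta(z).\]
Both $a\bv$ and $b\bv$ lie in the free module $\N$. Comparing a nonzero coordinate shows that $\zeta(z)\in F$.

\smallskip
\emph{Step 3: Galois theory.} Let $W_\Sigma$ be the stabilizer of $\Sigma$ in $W$. By Lemma~\ref{lN}(iii), the images of $\hbar$ and of the Casimir operators generate $F^{W_\Sigma}$. So $\zeta(\Z)=F^\Gamma$ for a subgroup $\Gamma\subset W_\Sigma$.

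The direction of $\Sigma_0$ is rational, so there is a unique choice of $\nu$ orthogonal to it. The group $W_\Sigma$ preserves $\Sigma_0$ and fixes this $\nu$. Translation by $\hbar\nu$ therefore identifies $F$ equivariantly with $k(\Sigma_0)(\hbar)$. We put
\[Z_0=\zeta^{-1}\big(k(\Sigma_0)^\Gamma\big).\]
Then $\Z=Z_0(\hbar)$, and $Z_0$ maps isomorphically onto $\ov\Z=Z$.

It remains to see that $Z_0$ is canonical. The map $k(\hbar)[\ft^*]^W\to\Z$ given by the Casimir operators involves no choice, since Levi subgroups are conjugate. Its kernel determines $\Sigma$ up to $W$. With the norm, it therefore determines the subfield of $\Z$ corresponding to $k(\Sigma_0)^{W_\Sigma}$. The field $Z_0$ is the algebraic closure of this subfield in $\Z$. Finally, a rescaling acts on $\ft^*$ by a homothety, which does not affect the construction.\fin

\section{General case}\label{s5}

\subsection{Partial Fourier transform}

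Consider any twisted action, and a normal vector subgroup $A\subset G$. After shrinking $X$, we may assume that $X\to Y=X/A$ is an affine bundle over a smooth variety, modelled on the vector bundle $\mathsf V$ with fibres $\fa/\fa_y$. By (\ref{iso}), $\mu$ restricts on $\fa_y$ to a linear form $\lambda_y$ which does not depend on $\hbar$. Put
\[X'=\{(y,\xi)\in Y\times\fa^*:\ \xi|_{\fa_y}=\lambda_y\}.\]
This is an affine bundle over $Y$, modelled on $\mathsf V^*$.

The fibre of $\widetilde X$ above $y$ is homogeneous under $A\times E$. At a point $(y,\xi)$ we push it out along the homomorphism $A\times E\to\mathbb G_a\times E_s$ given by $\xi$, by $\lambda|_{\fe_u}$ and by the identity of $E_s$. The equation of $X'$ says that this homomorphism is trivial on the stabilizer. Adjoining the line bundle $\det\mathsf V$, we obtain a $G$-equivariant principal bundle $\widetilde X'\to X'$ with group $\mathbb G_a\times E_s\times\mathbb G_m$. We give it the twists $\lambda'=(1,\lambda|_{\fe_s},0)$ and $\tau'=(0,\tau,1)$.

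\begin{lem}\label{lFourier}
The valued skew fields of the two twisted actions are isomorphic, equivariantly under $G$. The isomorphism takes $\mu(\fa)$ to the coordinates of the projection $X'\to\fa^*$.
\end{lem}

\pf Locally over $Y$ we have $\widetilde X=Y\times k^n\times E$, where $A\times E$ acts by translations. The substitution $\hbar\partial_w\mapsto\eta$, $w\mapsto-\hbar\partial_\eta$ identifies the two $k[\hbar]$-algebras of operators and has the stated effect on $\mu(\fa)$.

Changes of trivialization, and elements of $G$, have the form
\[(y,w,e)\longmapsto\big(\sigma(y),\ \alpha(y)w+w_0(y),\ e\cdot e_0(y)\cdot\ell_y(w)\big),\]
with $\alpha(y)$ and $\ell_y:k^n\to E_u$ linear. The substitution does not affect $\sigma$ or the gauge transformation $e_0$. It turns $\alpha$ into its contragredient, together with conjugation by the determinant. It turns $\ell_y$ into the translation of $\eta$ by $\lambda\circ\ell_y$. It turns $w_0$ into conjugation by $\exp(\langle\eta,w_0\rangle/\hbar)$. These are the corresponding transformations of $\widetilde X'$.\fin

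\subsection{Reduction to a stabilizer}\label{s52}

Let $F$ now denote the algebraic closure of $k(\mu(\fa))$ in $k(X')$. After shrinking $X'$ we have a smooth equivariant map $X'\to\Xi$ with $k(\Xi)=F$ and irreducible fibres. Let $\A'\subset\A$ be the skew field of operators along these fibres. Then
\[\A^A=\A',\qquad K^A=\ov{\A'}.\]
Indeed, choose a transcendence basis $x_1,\dots,x_r$ of $F$ in $\mu(\fa)$. The skew field $\A$ is the field of fractions of a ring $\A'[\partial_1,\dots,\partial_r]$. On this ring the $\mathrm{ad}\,x_i$ are commuting locally nilpotent derivations with joint kernel $\A'$. The left ideal of denominators of an $A$-invariant fraction is stable under them, so it contains a nonzero element of $\A'$. The fraction therefore lies in the ring, hence in $\A'$. The classical statement is proved in the same way.

Put $k'=F^G$, a central subfield of $\D$, and let $k_1$ be an algebraic closure of $k'$. Over $k_1$ the generic orbit in $\Xi$ is a homogeneous space $G_{k_1}/J$, and $X'$ becomes $G_{k_1}\times^JX_1$ with $X_1$ smooth and irreducible. Restricting $\widetilde X'$ gives a twisted action of $J^\circ$ on $X_1$ over $k_1$. Let $\A_1$ and $K_1$ be its skew field and its residue field.

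\begin{lem}\label{lslice}
One has $\D\otimes_{k'}k_1=\A_1^J$ and $\K\otimes_{k'}k_1=K_1^J$, compatibly with reduction.
\end{lem}

\pf Suppose a group $\Gamma$ acts on a field $F_2$ with fixed field $F_1$. Let $B$ be a skew field over $F_1$ such that $F_2\otimes_{F_1}B$ is an Ore domain. Then $\Frac(F_2\otimes_{F_1}B)^\Gamma=B$. Indeed, the left ideal of denominators of an invariant is a $\Gamma$-stable $F_2$-subspace, so it is spanned by elements of $B$.

Apply this to the skew field of operators along the fibres of $G_{k_1}\times X_1\to G_{k_1}$, with $F_2=k_1(G)$. Its $G$-invariants are $\A_1$, and its $J$-invariants are $\A'\otimes_{k'}k_1$. Taking invariants under both groups gives the first equality. The same argument applies to the residue fields.\fin

Let $\xi\in\fa^*\otimes k_1$ be the image of the base point of $G_{k_1}/J$. The group $A$ acts trivially on $X_1$, and acts on the principal bundle through $\xi$. So we obtain a twisted action of
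\[G_1=J^\circ/\ker\xi ,\]
whose moment map on $\fa/\ker\xi$ is the constant $\xi$.

\subsection{Symbols and centre}

\begin{theo}\label{t1}
For every twisted action of a connected linear algebraic group, the residue field of $\D=\A^G$ is $\K=K^G$. Moreover, given a norm on $G$, the centre of $\D$ has the form $\Z=Z_0(\hbar)$, where $Z_0\subset\Z^\circ$ is a canonical subfield containing $k$ which reduces isomorphically onto the Poisson centre of $\K$.
\end{theo}

\pf We use induction on $\dim G$, over all ground fields. If the unipotent radical $N$ is trivial, the action is elementary and Propositions~\ref{psymb} and~\ref{pcentre} apply.

Otherwise let $\fz_1\subset\fz_2$ be the first two terms of the ascending central series of $\fn$, and let $\fa$ be the centre of $\fz_2$. This is a characteristic abelian ideal containing $\fz_1$. We apply \S\ref{s52} to it. If $\dim G_1<\dim G$, the theorem holds for $G_1$ by induction.

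If $\dim G_1=\dim G$, then $\dim\fa=1$ and $\xi$ is nonzero and fixed by $G$. In this case $\fz_1=\fa$ and $\fz_2$ is a Heisenberg algebra. So $\fn=\fz_2+\mathfrak c$, where $\mathfrak c$ is the centralizer of $\fz_2$ in $\fn$. The ideal $\mathfrak c/\fz_1$ meets the centre of $\fn/\fz_1$ trivially, so it is zero. Thus $\fn=\fz_2$, and the action of $G_1$ is elementary. The theorem holds for it by Propositions~\ref{psymb} and~\ref{pcentre}.

Put $\D_1=\A_1^{J^\circ}$ and $\Gamma=J/J^\circ$. By averaging, the residue field of $\D_1^\Gamma$ is $K_1^J$. Lemma~\ref{lslice} then gives $\ov\D=\K$.

Write the centre of $\D_1$ as $Z_{1,0}(\hbar)$, with $Z_{1,0}$ canonical. By Lemma~\ref{lrigid}, an element which commutes with $\D_1^\Gamma$ commutes with $\D_1$. Since $\Gamma$ preserves $Z_{1,0}$, we get
\[\Z\otimes_{k'}k_1=Z_{1,0}^\Gamma(\hbar).\]
In the same way $Z_{1,0}^\Gamma$ reduces onto the Poisson centre $Z\otimes_{k'}k_1$ of $K_1^J$.

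Two base points of the generic orbit differ by an element of $G(k_1)$. This element gives an isomorphism between the two reduced actions, and it acts trivially on $\D\otimes_{k'}k_1$. So the subfield $Z_{1,0}^\Gamma$ does not depend on the base point, and it is stable under $\mathrm{Gal}(k_1/k')$. Its fixed field is the required $Z_0$. It is canonical because $\fa$ is characteristic.\fin

\subsection{The double commutant}

\begin{theo}\label{t2}
For every twisted action, $\D$ and $\Q$ are the commutants of each other in $\A$. The skew field $\Q$ has finite dimension over the one generated by $\hbar$ and $\mu(\g)$. Its residue field is the algebraic closure of $k(\bar\mu(\g))$ in $K$.
\end{theo}

\pf The last two assertions follow from \S\ref{s21} and Proposition~\ref{pKnop}. By Lemma~\ref{lrigid}, the commutant of $\Q$ is $\D$. Let $\D'\supset\Q$ be the commutant of $\D$. By Theorem~\ref{t1} and (\ref{dual}), $\D'$ has the same residue field as $\Q$. So the symbols of its elements lie in $\Frac\gr\fU_+$.

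Suppose that $\Psi\in\D'$ is not in $\Q$. Write $a\Psi=b$, with $a\neq0$ and $b$ in the generic stalk of $\sD$. Then $\B=a\fU_++b\fU_+$ is a free right $\fU_+$-module of rank $2$.

The generic stalk of $\sD$ is filtered free as a right module over that of $\sU$, with basis the monomials $e_\alpha$ in vector fields transverse to the orbits. For a suitable divisor $\Delta$ on $X^c$, the module $\B$ is contained in a finite sum $\bigoplus e_\alpha\,\Gamma(X^c,\cO(\Delta)\sU)$. So for the order filtration, $\gr\B$ embeds in a finite sum of copies of $\Gamma(\mathbb T,\cO(\Delta))$. It is therefore finitely generated, that is, the filtration is good.

All good filtrations give the same multiplicity, so $\gr\B$ has rank $2$ over $\gr\fU_+$. But $\B\subset a\D'$, so this rank is $1$. This is a contradiction.\fin

\section{Applications}\label{s6}

We first note that commutants are compatible with extension of scalars. Let $B$ be a skew field over a field $F_1$, and let $F_2/F_1$ be an extension such that $B\otimes F_2$ is a domain. If a subset of $B$ has commutant $B'$, its commutant in $\Frac(B\otimes F_2)$ is $\Frac(B'\otimes F_2)$. For an algebraic extension this is linear algebra. For one new variable it follows from the uniqueness of the monic denominator of least degree. The general case is a combination of the two.

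\subsection{Case of ordinary differential operators}

Take $\lambda=0$. Then $\A=\A_0(\hbar)$, where $\A_0$ is the skew field of differential operators on $X$ twisted by $\tau$. This covers functions, half-densities, and all powers of equivariant line bundles with exponent in $k$. Put $\D_0=\A_0^G$.

\begin{theo}\label{t3}
Let a connected linear algebraic group $G$ act on an irreducible variety $X$.
\begin{enumerate}
\item[(A)] Every homogeneous element of $k(T^*X)^G$ is the symbol of an element of $\D_0$.
\item[(B)] The commutant of $\D_0$ in $\A_0$ has finite dimension over the skew field generated by $\g$.
\item[(C)] There is an isomorphism from the Poisson centre of $k(T^*X)^G$ onto the centre of $\D_0$ which sends each homogeneous $\phi$ to an element with symbol $\phi$.
\end{enumerate}
\end{theo}

\pf We may replace $X$ by its smooth locus. We have $\D=\D_0(\hbar)$. The leading term of a polynomial in $\hbar$ over $\D_0$ is a sum of symbols of elements of $\D_0$. So the homogeneous elements of $\ov\D$ are exactly these symbols, and Theorem~\ref{t1} gives (A). Theorem~\ref{t2} gives (B).

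The rescalings $\hbar\mapsto c\hbar$ are automorphisms of the twisted action. Their fixed field in $\A$ is $\A_0$, and they act on $K$ by dilating the fibres. They preserve $Z_0$. Let $\phi\in Z$ be homogeneous of degree $d$, with lift $\widetilde\phi\in Z_0$. Then $\hbar^{-d}\widetilde\phi$ is fixed by the rescalings, so it is a central element of $\D_0$ with symbol $\phi$. The homogeneous elements generate $Z$, so we obtain a homomorphism from $Z$ to the centre of $\D_0$. Its image generates $\Z$ together with $\hbar$. Hence it is surjective.\fin

\paragraph{Remark 1:} The lifts in (A) are quotients of true invariant operators. Given $\Phi\in\D_0$, take a nonzero finite-dimensional $G$-module $V$ of global sections of its sheaf of denominators, twisted by $\cL^m$ with $m$ large. It defines two invariant differential operators $a,b$ with values in the bundle $\cL^m\otimes V^*$, such that $b=a\Phi$. If $G$ is solvable one can take $\dim V=1$.

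\subsection{Case of homogeneous spaces}

Let $k=\C$, let $H\subset G$ be a connected closed subgroup, and let $\lambda$ be a character of $\h$. Take $X=G/H$ and $\widetilde X=G/[H,H]$. Let $\tau$ be zero, or the character of half-densities. Then
\[\K=\C(\lambda+\h^\perp)^H .\]
For $s\in\C^\times$, let $\D_s$ be the skew field of invariant fractions of differential operators on $G/H$ twisted by $s\lambda+\tau$.

\begin{theo}\label{t4}
For all $s$ outside a countable set, the following statements hold. When $\lambda=0$ there is no exception.
\begin{enumerate}
\item[(i)] The centre of $\D_s$ is isomorphic to the Poisson centre of $\C(s\lambda+\h^\perp)^H$.
\item[(ii)] The skew field $\D_s$ is commutative if and only if $\C(s\lambda+\h^\perp)^H$ is Poisson commutative.
\end{enumerate}
\end{theo}

\pf The twisted action is defined over a countable algebraically closed field $k_0\subset\C$. We apply Theorem~\ref{t1} over $k_0$. Let $s$ be transcendental over $k_0$, and embed $k_0(\hbar)$ in $\C$ by $\hbar\mapsto1/s$. Then $\D_s=\Frac(\D\otimes_{k_0(\hbar)}\C)$. Its centre is $\Frac(Z_0\otimes_{k_0}\C)$, which is the Poisson centre of $\C(\lambda+\h^\perp)^H$. Dilation by $s$ identifies $\lambda+\h^\perp$ with $s\lambda+\h^\perp$ and multiplies the bracket by a constant. This proves (i).

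If $\D$ is commutative, then $\K=\ov\D$ is Poisson commutative. Conversely, if $\K=Z$, then $\Z$ and $\D$ have the same residue field. So $\Z$ is dense in $\D$, and $\D$ is commutative. This proves (ii). For $\lambda=0$ nothing depends on $s$.\fin

\paragraph{Remark 2:} The condition $\tau(\fe_u)=0$ cannot be removed from Theorem~\ref{t1}. Take $G=SL_2$, let $H$ be a maximal unipotent subgroup, and twist by a nonzero character. All such characters are conjugate, and the proof of Theorem~\ref{t4} shows that the invariant fractions are the rational functions of the Casimir operator. Their orders are even, whereas $\h^\perp$ carries an invariant linear function. An additive character must therefore be kept in the classical limit, as it is in \S\ref{s11}.

\end{document}
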